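# The radius of a random section of a symmetric convex body in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to universal constants, the radius of a random section of codimension $n$ of an origin-symmetric convex body $K\subset\mathbb R^N$, for every $K$ and every $1\le n<N$. It is of order $\min\{R(K),\sqrt n/s_n\}$, where $R(K)$ is the radius of $K$ and $s_n$ solves $\mathbb E\operatorname{dist}(G,s_nK)^2=N-n-\frac12$ for a standard Gaussian vector $G$. For bodies that need not be symmetric, this implies the main theorem of Guédon, Litvak, Tatarko and Vritsiou with one of its two terms deleted. It also gives a closed formula for all $p$-ellipsoids, $1<p<\infty$, which settles the cases they left open.

## 1. Introduction

Let $K\subset\mathbb R^N$ be a convex body with the origin in its interior, with gauge $\|\cdot\|_K$ and polar $K^\circ$. Let $G,g_1,g_2,\dots$ be independent standard Gaussian vectors in $\mathbb R^N$, and let $\Gamma_j$ be the matrix with rows $g_1,\dots,g_j$. Put
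$$R(K)=\max_{x\in K}|x|,\qquad \ell_*(K)=\mathbb E\max_{x\in K}\langle G,x\rangle,\qquad \mathcal R_n(K)=R(K\cap\ker\Gamma_n).$$
Thus $\mathcal R_n(K)$ is the radius of a uniformly distributed section of codimension $n$. Throughout, $1\le n<N$. The letters $c,C$ denote positive universal constants, and $\asymp$ denotes equivalence up to such constants. Subscripts indicate dependence on parameters.

### 1.1 Known results

**The low $M^*$-estimate** is due to Milman [Mi], Pajor and Tomczak-Jaegermann [PT], and Gordon [G2]. In its sharp localized form it says that if $\ell_*(K\cap rB_2^N)\le r(\sqrt n-t)$ with $t>0$, then $\mathcal R_n(K)\le r$ with probability at least $1-Ce^{-ct^2}$. Giannopoulos and Milman [GM] and Giannopoulos, Milman and Tsolomitis [GMT] proved lower bounds in terms of the same function of $r$, taken at a different level.

**Low-dimensional sections** are described by Dvoretzky's theorem and its extension by Klartag and Vershynin [KV]. Recently Mourtada [Mo] gave a two-sided estimate for the radius of low-dimensional random sections of symmetric bodies beyond the Dvoretzky range, in terms of local widths of the polar body.

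**Ellipsoids and $p$-ellipsoids** were studied in [HKNPU, HPS]. Extending that work, Guédon, Litvak, Tatarko and Vritsiou [GLTV, Theorem 1.1] proved the following for general $K$. Let $E$ be a subspace of codimension $k$, where $1\le k\le n$, let $P_E$ be the orthogonal projection onto it, and let $0<\varepsilon\le 1/(2C)$. Then, with probability at least $1-3(C\varepsilon)^{n-k+1}-ke^{-cn}$,
$$\mathcal R_n(K)\le \frac{6\sqrt{\log(1/\varepsilon)}}{\varepsilon}\sqrt{\frac{2n}{n-k+1}}\;R(P_EK)+\frac{2\sqrt n}{\varepsilon(n-k+1)}\,\ell_*(P_EK).\tag{1}$$
This bound and the low $M^*$-estimate are incomparable. The same paper gives two lower bounds, which are also incomparable.

To my knowledge, no formula for the order of $\mathcal R_n(K)$ valid for all $K$ and $n$ was known. Such a formula must resolve the codimension exactly, because $\mathcal R_n/\mathcal R_{n+1}$ can be arbitrarily large, as it is for an ellipsoid with $n+1$ long axes. Section 6 contains an example in which both upper bounds above miss the true order by at least a power of $n$.

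### 1.2 New results

For symmetric $K$ define
$$D_K(s)=N-\mathbb E\operatorname{dist}(G,sK)^2,\qquad s\ge0 .$$
This function increases continuously and strictly from $0$ to $N$ (see §2). Define $s_n=s_n(K)$ and $\rho_n(K)$ by
$$D_K(s_n)=n+\tfrac12,\qquad \rho_n(K)=\min\Big\{R(K),\ \frac{\sqrt n}{s_n}\Big\}.$$

**Theorem 1.** *For every origin-symmetric convex body $K\subset\mathbb R^N$, every $1\le n<N$ and every $t\ge1$,*
$$\mathbb P\big(\mathcal R_n(K)>t\,\rho_n(K)\big)\le \frac Ct,\qquad \mathbb P\big(\mathcal R_n(K)<\rho_n(K)/t\big)\le \frac{C}{t^{1/4}}.$$
*In particular, $\operatorname{Med}\mathcal R_n(K)\asymp\rho_n(K)$.*

Theorem 1 follows from more precise tail bounds.

**Theorem 2.** *Let $K$ be origin-symmetric and $1\le n<N$.*

*(a) For every $s>0$,*
$$\mathbb P\Big(\mathcal R_n(K)\ge\frac{10\sqrt n}{s}\Big)\le 23\exp\Big(-\int_s^\infty\big(n+1-D_K(u)\big)_+\,\frac{du}u\Big).$$

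*(b) For every $s\ge 2s_n$ and $t\ge1$,*
$$\mathbb P\Big(\mathcal R_n(K)\le c\min\Big\{R(K),\frac{\sqrt n}{ts}\Big\}\Big)\le 64\,t^{-(D_K(s)-n)/2}.$$

For regular bodies these probabilities are exponentially small. Suppose that $s_{n-j}\ge s_n/A$ and $s_{n+j}\le As_n$. Take $s=s_{n-j}/e$ in (a), and $s=2s_{n+j}$, $t=e^2$ in (b). Then $\mathcal R_n(K)\asymp_A\rho_n(K)$ with probability at least $1-87e^{-j}$.

Part (a) also shows that the first term of (1), and the term $ke^{-cn}$ in its probability, can be deleted.

**Corollary 3.** *Let $K$ be any convex body with the origin in its interior, not necessarily symmetric. Let $0\le k\le n<N$, let $E$ have codimension $k$, and let $\varepsilon>0$. With probability at least $1-23(55\varepsilon)^{n-k+1}$,*
$$\mathcal R_n(K)\le\frac{2\sqrt n}{\varepsilon(n-k+1)}\,\ell_*(P_EK).$$

The case $k=0$ is the classical low $M^*$-estimate, so this one inequality contains both that estimate and (1).

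For $\sigma_1\ge\dots\ge\sigma_N>0$, let $\mathcal E_p=\{x:\sum_i|x_i/\sigma_i|^p\le1\}$.

**Theorem 4.** *Let $1<p<\infty$, $q=p/(p-1)$ and $S_k=(\sum_{i>k}\sigma_i^q)^{1/q}$. Let $k$ be the smallest integer in $\{0,\dots,n\}$ with $S_k^q\ge(n+1-k)\sigma_{k+1}^q$. Then*
$$\operatorname{Med}\mathcal R_n(\mathcal E_p)\asymp\rho_n(\mathcal E_p)\asymp_p\min\Big\{R(\mathcal E_p),\ \sqrt n\Big(\sum_{i\le k}\sigma_i^{-p}\Big)^{-1/p},\ \frac{\sqrt n\,S_k}{n+1-k}\Big\}.$$
*The middle term is omitted if $k=0$.*

**Remarks.**

1. Symmetry is necessary in Theorem 1. Take $K=[-\varepsilon,1]^2$ and $n=1$. Then $\mathcal R_1\ge1$ on an event of probability $1/2$, and almost surely on its complement $\mathcal R_1\to0$ as $\varepsilon\to0$. So no deterministic quantity can play the role of $\rho_n$.

2. For any convex body $K$ we have $\max_y\operatorname{diam}(K\cap\Gamma_n^{-1}y)=\mathcal R_n(K-K)$. Hence Theorem 1 determines the diameter of Gaussian information for every convex body, symmetric or not.

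3. The bound $C/t$ is optimal. For $K=[-A,A]\times[-1,1]$, inequality (3) below gives $\rho_1\le4$, while $\mathcal R_1\ge\min\{A,1/|\sin\phi|\}$ for a uniform angle $\phi$. I do not claim that the exponent $1/4$ is optimal.

### 1.3 Method and tools

For a convex cone, $N-\mathbb E\operatorname{dist}(G,\cdot)^2$ is the statistical dimension of [ALMT]. For other uses of Gaussian metric projections onto dilates of a body, see [PZ]. Gordon's theorem and the general concentration bounds for conic intrinsic volumes leave a window in the codimension that can be of order $\sqrt n$. We remove this window by a Laplace transform estimate, Lemma 5, which uses the symmetry of $K$.

We write $\Pi_A$ for the metric projection onto a closed convex set $A$, $\xi$ for a standard normal variable, and $\chi_j$ for the length of a standard Gaussian vector in $\mathbb R^j$. Besides Gaussian isoperimetry, we use the following known facts.

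**(F1) Conic Crofton and Steiner formulas** ([ALMT, §5], [MT, Proposition 4.6]). Let $\mathcal C\subset\mathbb R^m$ be a closed convex cone that is not a subspace, with conic intrinsic volumes $v_i\ge0$. Let $H$ be a uniform random subspace of codimension $j$, and let $\widehat G$ be standard Gaussian in $\mathbb R^m$. Then, for $a>0$,
$$\mathbb P(\mathcal C\cap H\ne\{0\})=2(v_{j+1}+v_{j+3}+\cdots),\qquad \sum_ia^iv_i=\mathbb E\exp\Big(\frac{1-a^{-2}}2|\Pi_{\mathcal C}\widehat G|^2\Big).$$

**(F2) Hu's correlation inequality** [Hu]. If $f,g$ are even, convex and square integrable for the Gaussian measure, then $\mathbb Ef(G)g(G)\ge\mathbb Ef(G)\,\mathbb Eg(G)$.

**(F3) Gordon's min-max inequality with concentration** ([G1]; see [GLTV, Theorem 4.2]). Let $L\subset\mathbb R^N$ be compact, convex and symmetric, and let $\Gamma'$ be a $d\times N$ standard Gaussian matrix. With probability at least $1-e^{-2d}$,
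$$\min_{|u|=1}\max_{x\in L}\langle\Gamma'x,u\rangle\ge\ell_*(L)-3\sqrt d\,R(L).$$

**(F4)** The median of $\chi_j^2$ lies in $[j-1,j]$ [CR]. Also $\mathbb P(|\xi|\ge\tau)\ge e^{-\tau^2}/\sqrt2$ for $\tau\ge0$, as follows from $(\tau+u)^2/2\le\tau^2+u^2$.

## 2. The function $D_K$

From now on $K$ is symmetric unless stated otherwise, and $D=D_K$. Put
$$F_s(z)=\max_{x\in sK}\Big(\langle z,x\rangle-\frac{|x|^2}2\Big)=\frac{|z|^2-\operatorname{dist}(z,sK)^2}2,$$
so that $D(s)=2\,\mathbb EF_s(G)$.

The function $F_s(z)$ is even and convex in $z$, and concave and nondecreasing in $s$. Hence $D$ is concave and nondecreasing. It is continuous, with $D(0)=0$, $D<N$ and $D(s)\to N$ as $s\to\infty$. By concavity it is therefore strictly increasing.

For $s>0$ write $X=\Pi_{sK}z$ and $Y=z-X$. Then $F_s$ is $C^1$ and
$$\nabla F_s=X,\qquad 2F_s=|X|^2+2\langle X,Y\rangle,\qquad s\,\partial_sF_s=\langle X,Y\rangle.\tag2$$
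The last identity follows from $F_s(z)=s^2F_1(z/s)$. Both $F_s$ and $\langle X,Y\rangle$ lie in $[0,sR(K)|z|]$, which justifies the differentiations under the integral sign below.

We need two comparisons. If $E$ has codimension $k<N$, then $\operatorname{dist}(G,sK)\ge\operatorname{dist}(P_EG,sP_EK)$. Computing $D_{P_EK}$ inside $E$, we get
$$D_K(s)\le k+D_{P_EK}(s)\le k+2s\,\ell_*(P_EK).\tag3$$
Next, for $x\in sK$ and $y\in uK^\circ$,
$$2\langle z,y\rangle-|y|^2=2\langle z-x,y\rangle-|y|^2+2\langle x,y\rangle\le|z-x|^2+2su.$$
Optimizing over $x$ and $y$ and taking expectations gives
$$D_{K^\circ}(u)\le N-D_K(s)+2su.\tag4$$

**Lemma 5.** *For $s>0$ and $a\ge1$,*
$$\log\mathbb E\exp\big((1-a^{-2})F_{as}(G)\big)\le\int_s^{as}D(u)\,\frac{du}u.$$

*Proof.* Call the left side $\psi(a)$, so that $\psi(1)=0$. Put $\theta=1-a^{-2}$, $X=\Pi_{asK}z$ and $Y=z-X$. Let $\nu$ be the probability measure with density proportional to $e^{-V}$, where $V(z)=|z|^2/2-\theta F_{as}(z)$. By (2),
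$$a\psi'(a)=\mathbb E_\nu\big[2a^{-2}F_{as}+\theta\langle X,Y\rangle\big]=\mathbb E_\nu\big[a^{-2}|X|^2+(1+a^{-2})\langle X,Y\rangle\big].$$
Since $\nabla V=a^{-2}X+Y$, integration by parts gives
$$N=\mathbb E_\nu\langle z,\nabla V\rangle=\mathbb E_\nu\langle X+Y,\,a^{-2}X+Y\rangle=a\psi'(a)+\mathbb E_\nu|Y|^2.$$
The functions $|Y|^2=\operatorname{dist}(z,asK)^2$ and $e^{\theta F_{as}(z)}$ are even and convex. So (F2) gives
$$\mathbb E_\nu|Y|^2\ge\mathbb E\operatorname{dist}(G,asK)^2=N-D(as).$$
Thus $a\psi'(a)\le D(as)$, and the lemma follows by integration. ∎

The next lemma says that $D$ can be nearly constant only near integer values. Hermite expansions are used in a similar way, for projections onto cones, by Kabluchko [Ka]; see also [GNP].

**Lemma 6.** *For $s>0$, $\operatorname{dist}(D(s),\mathbb Z)\le2sD'(s)$. Consequently*
$$\int_0^{s_n}(D(u)-n)_+\,\frac{du}u\le1.\tag5$$

*Proof.* Let $X=\Pi_{sK}G$ and $Q=\mathbb E\langle X,G-X\rangle\ge0$. By (2), $sD'(s)=2Q$.

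The map $\Pi_{sK}$ is the $1$-Lipschitz gradient of a convex function. So its Jacobian $J$ at $G$ exists almost surely and satisfies $0\preceq J\preceq I$. Let $M=\mathbb EJ=\mathbb E[XG^{\mathsf T}]$.

Since $\Pi_{sK}$ is odd, the Hermite expansion of $X-MG$ contains only degrees at least $3$. With $\eta=\mathbb E|X-MG|^2$, this gives
$$\operatorname{tr}M\ge\mathbb E\|J\|_{HS}^2\ge\operatorname{tr}M^2+3\eta.$$
Hence
$$Q=\operatorname{tr}M-\operatorname{tr}M^2-\eta\ge\tfrac23\operatorname{tr}(M-M^2)\ge\tfrac13\operatorname{dist}(\operatorname{tr}M,\mathbb Z).$$
The last step applies $\lambda(1-\lambda)\ge\frac12\operatorname{dist}(\lambda,\mathbb Z)$ to the eigenvalues $\lambda\in[0,1]$ of $M$. Since $D(s)=\operatorname{tr}M+Q$, we get $\operatorname{dist}(D(s),\mathbb Z)\le4Q=2sD'(s)$.

On the interval where $n\le D\le n+\frac12$, this says $(D(u)-n)/u\le2D'(u)$. Integrating gives (5). ∎

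## 3. Minimum-norm solutions of random linear systems

For $1\le j\le N$, let $h$ be a standard Gaussian vector in $\mathbb R^j$ independent of $\Gamma_j$. Define
$$Z_j=Z_j(K)=\min\{\|x\|_K:\Gamma_jx=h\},\qquad W_j=\max\{\langle g_j,x\rangle:x\in K\cap\ker\Gamma_{j-1}\},$$
where $\ker\Gamma_0=\mathbb R^N$. Note that $\min\{\|x\|_K:\Gamma_jx=e_j\}=1/W_j$. By rotation invariance in $\mathbb R^j$,
$$Z_j\overset{d}{=}\chi_j/W_j,\qquad\text{with $\chi_j$ independent of $\Gamma_j$.}\tag6$$

The subspace $H=\{(x,t):\Gamma_jx=th\}\subset\mathbb R^{N+1}$ is uniformly distributed of codimension $j$. For $\lambda>0$ let $\mathcal C(K,\lambda)=\{(x,t):\|x\|_K\le\lambda t\}$. Then
$$Z_j\le\lambda\iff\mathcal C(K,\lambda)\cap H\ne\{0\}.\tag7$$

**Lemma 7.** *Let $a\ge2$ and $I(x)=\int_x^{ax}(D(u)-j)\,du/u$. Suppose that $I(x)\le\alpha+\beta x$ for all $x>0$. Then for all $\lambda>0$,*
$$\mathbb P(Z_j\le\lambda)\le8\exp(\alpha+3\beta^2\lambda^2).$$
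*In particular, if $\kappa\ge0$ and $D(u)\le j-\Delta+\kappa u$ for all $u$, then*
$$\mathbb P(Z_j\le\lambda)\le8a^{-\Delta}\exp(3a^2\kappa^2\lambda^2).\tag8$$

*Proof.* Let $\mathcal C=\mathcal C(K,\lambda)$ and $\theta=1-a^{-2}\ge\frac34$. Let $\xi$ be independent of $G$. By (7) and (F1),
$$\mathbb P(Z_j\le\lambda)\le2a^{-j-1}\,\mathbb E\exp\Big(\frac\theta2|\Pi_{\mathcal C}(G,\xi)|^2\Big).\tag9$$
For a cone, $\frac12|\Pi_{\mathcal C}w|^2=\max_{y\in\mathcal C}(\langle w,y\rangle-\frac12|y|^2)$. Therefore
$$\tfrac12|\Pi_{\mathcal C}(G,\xi)|^2=\sup_{t\ge0}\Big(\xi t-\frac{t^2}2+F_{\lambda t}(G)\Big).$$

Split the range of $t$ into the intervals $T_k=[ak,a(k+1)]$, $k\ge0$. For real $\zeta$,
$$\theta\Big(\zeta t-\frac{t^2}2\Big)-\frac{\zeta^2}2=-\frac{(\zeta-\theta t)^2}2-\frac{\theta t^2}{2a^2}.$$
Also $\int\sup_{t\in T_k}e^{-(\zeta-\theta t)^2/2}\,d\zeta=\sqrt{2\pi}+\theta a$. Hence
$$\mathbb E\sup_{t\in T_k}e^{\theta(\xi t-t^2/2)}\le\Big(1+\frac{\theta a}{\sqrt{2\pi}}\Big)e^{-\theta k^2/2}\le a\,e^{-3k^2/8}.$$
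On $T_k$ we have $F_{\lambda t}\le F_{a(k+1)\lambda}$, and Lemma 5 gives
$$\mathbb E\exp\big(\theta F_{a(k+1)\lambda}(G)\big)\le a^j\,e^{I((k+1)\lambda)}.$$

In (9), bound the supremum over $k$ by a sum and use independence. With $y=\beta\lambda$,
$$\mathbb P(Z_j\le\lambda)\le2\sum_{k\ge0}\exp\Big(-\frac{3k^2}8+\alpha+y(k+1)\Big).$$
Now $y(k+1)\le k^2/8+3y^2+\frac14$, and $2e^{1/4}\sum_{k\ge0}e^{-k^2/4}\le2e^{1/4}(1+\sqrt\pi)<8$. This proves the first claim.

Under the hypothesis of (8), $I(x)\le-\Delta\log a+a\kappa x$, so (8) follows. ∎

The opposite tail follows by duality.

**Lemma 8.** *If $\Delta>0$ and $D(s)\ge j-1+\Delta$, then for every $t\ge1$,*
$$\mathbb P\big(Z_j>10s\sqrt{t/\Delta}\,\big)\le8t^{-\Delta/2}.$$

*Proof.* Let $\lambda=10s\sqrt{t/\Delta}$. If $Z_j>\lambda$, then $H$ misses the compact convex set $\lambda K\times\{1\}$. By separation there is $(y,\tau)\in H^\perp$ with $\langle y,x\rangle+\tau>0$ for all $x\in\lambda K$. This means $\|y\|_{K^\circ}<\tau/\lambda$, so $H^\perp$ meets $\mathcal C(K^\circ,1/\lambda)$ nontrivially.

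The subspace $H^\perp$ is uniform of codimension $N+1-j$. So (7) gives
$$\mathbb P(Z_j(K)>\lambda)\le\mathbb P\big(Z_{N+1-j}(K^\circ)\le1/\lambda\big).$$
By (4), $D_{K^\circ}(u)\le(N+1-j)-\Delta+2su$. Apply (8) to $K^\circ$ with $a=e\sqrt t$ and $\kappa=2s$. The resulting bound is
$$8t^{-\Delta/2}\exp\Big(-\Delta+\frac{12e^2}{100}\Delta\Big)\le8t^{-\Delta/2}.\qquad∎$$

## 4. The upper bound

**Proof of Theorem 2(a).** We may assume $D(s)<n+1$, since otherwise the claim is trivial. Fix $b\ge s$ with $D(b)\le n+1$, and put
$$x_0=s/2,\qquad a=b/x_0\ge2,\qquad\delta=D(b)-D(x_0)>0.$$
We use Lemma 7 with $j=n+1$. The function $I(x)=\int_1^a(D(vx)-n-1)\,dv/v$ is concave, and $x_0I'(x_0)=\delta$. So $I(x)\le I(x_0)-\delta+\delta x/x_0$ for all $x>0$. Lemma 7 gives
$$\mathbb P\Big(Z_{n+1}\le\frac{x_0}{\sqrt{6\delta}}\Big)\le8e^{I(x_0)-\delta/2}.\tag{10}$$

Condition on $\Gamma_n$, and suppose that $\mathcal R_n(K)\ge10\sqrt n/s=5\sqrt n/x_0$. If $x$ is a longest vector of $K\cap\ker\Gamma_n$, then $W_{n+1}\ge|\langle g_{n+1},x\rangle|$. By (F4), with conditional probability at least $e^{-\delta/2}/(2\sqrt2)$ we have both
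$$W_{n+1}\ge\frac{5\sqrt n}{x_0}\sqrt{\frac\delta2}\qquad\text{and}\qquad\chi_{n+1}\le\sqrt{n+1}\le\sqrt{2n}.$$
On that event, $\chi_{n+1}/W_{n+1}\le2x_0/(5\sqrt\delta)\le x_0/\sqrt{6\delta}$. We compare with (10), using (6). The factors $e^{-\delta/2}$ cancel, and
$$\mathbb P\Big(\mathcal R_n(K)\ge\frac{10\sqrt n}s\Big)\le16\sqrt2\,e^{I(x_0)}\le23\exp\Big(-\int_s^b(n+1-D(u))\,\frac{du}u\Big).$$
Finally, let $b$ increase to $\sup\{u:D(u)<n+1\}$, which is infinite when $n+1=N$. ∎

**Proof of Corollary 3.** We may assume $20\varepsilon<1$. Put $d=n-k+1$, $\ell=\ell_*(P_EK)$ and $b=d/(4\ell)$. The symmetric body $K-K$ contains $K$, and $\ell_*(P_E(K-K))=2\ell$. By (3),
$$n+1-D_{K-K}(u)\ge d\,(1-u/b).$$
Apply Theorem 2(a) to $K-K$ with $s=20\varepsilon b$. Then $10\sqrt n/s=2\sqrt n\,\ell/(\varepsilon d)$, and the integral is at least $d\log(b/s)-d$. So the failure probability is at most $23(20e\varepsilon)^d\le23(55\varepsilon)^d$. ∎

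## 5. The lower bound

Lemma 8 shows that the section has large mean width. If it also had small radius, we could solve many further random equations at almost no cost in norm. Lemma 7 rules this out.

**Proof of Theorem 2(b).** Put
$$\Delta=D(s)-n\ge\tfrac12,\qquad\lambda=10s\sqrt{t/\Delta},\qquad d=\lceil10^6\,t\Delta\rceil,\qquad r=\frac{\sqrt n}{24\lambda\sqrt d}.$$
Then $\lambda\sqrt d\le15000\,ts$, so $r\ge c\sqrt n/(ts)$. It therefore suffices to prove
$$\mathbb P\big(\mathcal R_n(K)\le\min\{R(K)/4,\ r\}\big)\le64t^{-\Delta/2}.\tag{11}$$

**Case 1: $d>n$.** As in the proof of [GLTV, Theorem 1.8], we correct a longest vector of $K$ so that it lies in the kernel.

Choose a unit vector $v$ with $R(K)v\in K$, and let $K'=P_{v^\perp}K$. For $x\in K$ we have $\pm\langle x,v\rangle v\in K$, so $K'\subset2K$. By (3), $D_{K'}(s)\ge n-1+\Delta$.

The vector $\Gamma_nv$ is standard Gaussian and is independent of the restriction of $\Gamma_n$ to $v^\perp$. Apply Lemma 8 to $K'$ with $j=n\le N-1$. With probability at least $1-8t^{-\Delta/2}$, there is $y\in\lambda K'$ with $\Gamma_ny=\Gamma_nv$. Then
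$$v-y\in\ker\Gamma_n,\qquad|v-y|\ge1,\qquad\|v-y\|_K\le\frac1{R(K)}+2\lambda.$$
Hence $\mathcal R_n(K)\ge\frac13\min\{R(K),1/\lambda\}$. Since $r<1/(24\lambda)$ in this case, (11) follows.

**Case 2: $d\le n$.** Let $L=K\cap\ker\Gamma_n$ and $w=\sqrt n/(4\lambda)=6r\sqrt d$.

*Step 1: the width of $L$ is large.* Condition on $\Gamma_n$ and suppose $\ell_*(L)\le w$. The conditional mean of $W_{n+1}$ is $\ell_*(L)$. By Markov's inequality and (F4), with conditional probability at least $\frac14$ we have $W_{n+1}\le2w$ and $\chi_{n+1}\ge\sqrt n$. On that event $\chi_{n+1}/W_{n+1}\ge2\lambda$. By (6) and Lemma 8,
$$\mathbb P(\ell_*(L)\le w)\le4\,\mathbb P(Z_{n+1}>\lambda)\le32t^{-\Delta/2}.\tag{12}$$

*Step 2: large width and small radius rarely occur together.* Let
$$\mathcal A=\{\ell_*(L)>w,\ R(L)\le r\}.$$
We may assume $\mathbb P(\mathcal A)>0$. Since $\ell_*(L)\le\sqrt{N-n}\,R(L)$ almost surely, this forces $N-n\ge36d$. In particular $Z_{n+d}$ is defined.

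Condition on $\Gamma_n$ and suppose that $\mathcal A$ holds. Let $\Gamma'$ have rows $g_{n+1},\dots,g_{n+d}$. By (F3), with conditional probability at least $\frac12$, the support function of $\Gamma'L$ is at least $w/2$ on the unit sphere. Then $\Gamma'L\supset\frac w2B_2^d$. So some $x\in K$ satisfies $\Gamma_{n+d}x=\frac w2e_{n+d}$, and $W_{n+d}\ge w/2$.

Independently, $\chi_{n+d}\le\sqrt{2n}$ with probability at least $\frac12$. When both events occur, $\chi_{n+d}/W_{n+d}\le8\sqrt2\,\lambda\le12\lambda$. By (6),
$$\mathbb P(\mathcal A)\le4\,\mathbb P(Z_{n+d}\le12\lambda).$$

Since $s\ge2s_n$, we have $D(s)-D(s/2)\le\Delta$. Monotonicity (for $u\le s$) and concavity (for $u\ge s$) give
$$D(u)\le n+\Delta+\frac{2\Delta}s\,u=(n+d)-(d-\Delta)+\frac{2\Delta}s\,u.$$
Apply (8) with $j=n+d$, $a=2$, $\kappa=2\Delta/s$, and $d-\Delta$ in place of $\Delta$. This gives
$$\mathbb P(\mathcal A)\le32\cdot2^{-(d-\Delta)}\exp(691200\,t\Delta)\le32e^{-t\Delta}\le32t^{-\Delta/2}.$$
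Here we used $d-\Delta\ge(10^6-1)t\Delta$ and $(10^6-1)\log2>693000$. Together with (12), this proves (11). ∎

**Proof of Theorem 1.** By (5), for $t\ge1$,
$$\int_{s_n/t}^{s_n}(n+1-D(u))\,\frac{du}u\ge\log t-1.$$
Theorem 2(a) with $s=s_n/t$ therefore gives $\mathbb P(\mathcal R_n(K)\ge10t\sqrt n/s_n)\le23e/t$. Since $\mathcal R_n(K)\le R(K)$ always, the first bound follows after rescaling $t$.

For the second bound, use Theorem 2(b) with $s=2s_n$, where $D(s)-n\ge\frac12$, and rescale $t$. ∎

## 6. $p$-ellipsoids

**Proof of Theorem 4.** Let $K=\mathcal E_p$ and
$$\mu=\min\Big\{\|v\|_K:\ v\in[0,1]^N,\ \sum_iv_i\ge n+1\Big\}.\tag{13}$$
By Theorem 1, it suffices to prove that
$$\mu^p=\sum_{i\le k}\sigma_i^{-p}+\Big(\frac{n+1-k}{S_k}\Big)^p\qquad\text{and}\qquad\frac\mu{4\sqrt q}\le s_n\le8\sqrt p\,\mu.$$
We use the bound $\|\xi\|_{L_r}\le\sqrt r$ for $r\ge1$.

*The value of $\mu$.* The index $k$ exists because $k=n$ satisfies the condition. Define $\omega>0$ by $\omega^q=S_k^q/(n+1-k)$. Then $\sigma_{k+1}\le\omega$. If $k\ge1$, the minimality of $k$ gives $\omega<\sigma_k$. So the numbers $v_i=\min\{1,(\sigma_i/\omega)^q\}$ have sum $n+1$.

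Each $v_i$ minimizes $x\mapsto x^p/\sigma_i^p-p\,\omega^{-p}x$ on $[0,1]$. Summing over $i$ shows that $v$ is a minimizer in (13). Computing $\|v\|_K^p$, with $pq=p+q$, gives the stated value.

*Lower bound for $s_n$.* Let $X=\Pi_{s_nK}G$ and $m_i=|\mathbb EX_iG_i|$. Hölder's inequality gives $m_i\le\sqrt q\,\|X_i\|_{L_p}$, so $\|m\|_K\le\sqrt q\,s_n$. Since $\mathbb EX_i^2\ge m_i^2$,
$$n+\tfrac12=\sum_i\mathbb E(2G_iX_i-X_i^2)\le\sum_i(2m_i-m_i^2)\le\sum_i\min\{1,2m_i\}.$$
We claim that $\sum_i\min\{1,4m_i\}\ge n+1$. Let $l$ be the number of $i$ with $m_i\ge\frac14$. The claim is clear if $l\ge n+1$. Otherwise the sum is at least $l+2(n+\frac12-l)\ge n+1$. Hence $\mu\le4\|m\|_K\le4\sqrt q\,s_n$.

*Upper bound for $s_n$.* Let $V=\operatorname{diag}(v)$, with $v$ the minimizer above. Put $s=8\sqrt p\,\mu$ and $B=\{z:\|Vz\|_K\le s\}$. Since $\mathbb E\|VG\|_K\le\sqrt p\,\mu$, we have $\mathbb P(G\in B)\ge\frac78>\mathbb P(\xi\le1)$.

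Let $U=G-\Pi_BG$. Gaussian isoperimetry gives $\mathbb E|U|^2\le\mathbb E(\xi-1)_+^2<\frac14$. Since $V\Pi_BG\in sK$,
$$\operatorname{dist}(G,sK)^2\le|(I-V)G+VU|^2\le|(I-V)G|^2+|V(I-V)G|^2+2|U|^2.$$
Taking expectations,
$$N-D(s)\le\sum_i(1-v_i)^2(1+v_i^2)+\tfrac12\le\sum_i(1-v_i)+\tfrac12=N-n-\tfrac12.$$
Thus $s_n\le s$. ∎

We finish with three applications. For $0\le l\le n$, every admissible $v$ in (13) satisfies $n+1-l\le\sum_{i>l}v_i\le\|v\|_KS_l$. Hence
$$\mu\ge\frac{n+1-l}{S_l}.\tag{14}$$

**Polynomial decay.** Let $l=\lfloor n/2\rfloor$ and suppose that $\sigma_{l+1}\le A\sigma_{n+1}$. Put $\tau_i=\min\{\sigma_i,\sigma_{n+1}\}$ and $T=\|\tau\|_q\ge S_l/A$. The vector $v_i=(n+1)(\tau_i/T)^q$ is admissible in (13), and $\|v\|_K\le(n+1)/T$. Together with (14), this gives
$$\operatorname{Med}\mathcal R_n(\mathcal E_p)\asymp_{p,A}\min\Big\{R(\mathcal E_p),\ \frac1{\sqrt n}\Big(\sum_{i>n/2}\sigma_i^q\Big)^{1/q}\Big\}.$$
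This applies to $\sigma_i\asymp i^{-\alpha}\log^{-\beta}(i+1)$, $\alpha>0$, for all $n<N$. It closes the gaps between the upper and lower bounds for $1<p<2$ in [GLTV, §6.2]. For example, if $1<p<2$, $\beta=0$ and $\alpha<1/q$, the order is $\min\{1,N^{1/q-\alpha}/\sqrt n\}$ for every $n<N$. In [GLTV] the two bounds match for $n\lesssim N^{2/q}$ and for $n\asymp N$.

**Two-valued sequences.** Let $\sigma_1=\dots=\sigma_m\ge\sigma_{m+1}=\dots=\sigma_N$, with $1\le m\le n$, and put $d=n+1-m$. Test (13) with $v_i=1$ for $i\le m$ and $v_i=d/(N-m)$ for $i>m$. Together with (14), this gives
$$\frac d{S_m}\le\mu\le\frac{m^{1/p}}{\sigma_1}+\frac d{S_m}.\tag{15}$$
For $p=2$ we obtain
$$\operatorname{Med}\mathcal R_n(\mathcal E_2)\asymp\min\Big\{\sigma_1,\ \frac{\sqrt{n(N-m)}}{n+1-m}\,\sigma_N\Big\}.$$
When $N=2n=2m$ this is $\min\{\sigma_1,n\sigma_N\}$. That answers the question at the end of [GLTV, §6.3], where the bounds were $c\sqrt n\,\sigma_N$ and $Cn\sigma_N$.

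**A body for which both earlier upper bounds are far from sharp.** In the two-valued setting, take $1<p<2$, $d=\lceil n^{1/3}\rceil$, $m=n+1-d$, $N=m+2d$ and $\sigma_N=1$. Fix a large $n$ and let $\sigma_1\to\infty$. By (15), the true order is $\sqrt n\,d^{-1/p}$.

The low $M^*$-estimate gives no bound independent of $\sigma_1$. Indeed, for any fixed $r$, eventually $\mathcal E_p\supset rB_2^m$. Then $\ell_*(\mathcal E_p\cap rB_2^N)\ge r\sqrt{m-1}=r(\sqrt n-o(1))$.

For (1), suppose that $R(P_E\mathcal E_p)$ stays bounded as $\sigma_1\to\infty$. Then any limit of the subspaces $E$ lies in the span of the $2d$ short axes and has dimension at least $N-n>d$. This forces $k\ge m$ and $\max_i|P_Ee_i|^2\ge\frac12$ in the limit. So the right side of (1) is at least $c\sqrt{n/d}$. This exceeds the true order by the factor $d^{1/p-1/2}$, a power of $n$.

## References

[ALMT] D. Amelunxen, M. Lotz, M. B. McCoy, J. A. Tropp, *Living on the edge: phase transitions in convex programs with random data*, Inf. Inference 3 (2014), 224–294.

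[CR] J. Chen, H. Rubin, *Bounds for the difference between median and mean of gamma and Poisson distributions*, Statist. Probab. Lett. 4 (1986), 281–283.

[G1] Y. Gordon, *Some inequalities for Gaussian processes and applications*, Israel J. Math. 50 (1985), 265–289.

[G2] Y. Gordon, *On Milman's inequality and random subspaces which escape through a mesh in $\mathbb R^n$*, Lecture Notes in Math. 1317 (1988), 84–106.

[GLTV] O. Guédon, A. E. Litvak, K. Tatarko, B.-H. Vritsiou, *On random diameters of convex bodies*, arXiv:2609.24131.

[GM] A. Giannopoulos, V. Milman, *On the diameter of proportional sections of a symmetric convex body*, Int. Math. Res. Not. 1997, no. 1, 5–19.

[GMT] A. Giannopoulos, V. Milman, A. Tsolomitis, *Asymptotic formulas for the diameter of sections of symmetric convex bodies*, J. Funct. Anal. 223 (2005), 86–108.

[GNP] L. Goldstein, I. Nourdin, G. Peccati, *Gaussian phase transitions and conic intrinsic volumes: Steining the Steiner formula*, Ann. Appl. Probab. 27 (2017), 1–47.

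[HKNPU] A. Hinrichs, D. Krieg, E. Novak, J. Prochno, M. Ullrich, *Random sections of ellipsoids and the power of random information*, Trans. Amer. Math. Soc. 374 (2021), 8691–8713.

[HPS] A. Hinrichs, J. Prochno, M. Sonnleitner, *Random sections of $\ell_p$-ellipsoids, optimal recovery and Gelfand numbers of diagonal operators*, J. Approx. Theory 293 (2023), 105919.

[Hu] Y. Hu, *Itô–Wiener chaos expansion with exact residual and correlation, variance inequalities*, J. Theoret. Probab. 10 (1997), 835–848.

[Ka] Z. Kabluchko, *Central limit theorems for conic intrinsic volumes and Wiener chaos analysis of convex cones*, arXiv:2611.39126.

[KV] B. Klartag, R. Vershynin, *Small ball probability and Dvoretzky's theorem*, Israel J. Math. 157 (2007), 193–207.

[Mi] V. Milman, *Random subspaces of proportional dimension of finite dimensional normed spaces: approach through the isoperimetric inequality*, Lecture Notes in Math. 1166 (1985), 106–115.

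[Mo] J. Mourtada, *Quantitative characterization of Gaussian small ball probabilities*, arXiv:2611.17071.

[MT] M. B. McCoy, J. A. Tropp, *From Steiner formulas for cones to concentration of intrinsic volumes*, Discrete Comput. Geom. 51 (2014), 926–963.

[PT] A. Pajor, N. Tomczak-Jaegermann, *Subspaces of small codimension of finite-dimensional Banach spaces*, Proc. Amer. Math. Soc. 97 (1986), 637–642.

[PZ] R. Pathak, N. Zhivotovskiy, *Gaussian width of convex sets via integral decompositions, projections, and the distribution of intrinsic volumes*, arXiv:2603.02714.
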